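\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[twr]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Projections of a given rank]{Small-norm projections of a given rank in finite-dimensional normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s(n,k)$ be the least number such that every $n$-dimensional real normed space admits a projection of rank $k$ and norm at most $s(n,k)$. We determine this quantity up to absolute constants in the exponent: for an absolute $k_0$ and all $k_0\le k\le n/2$,
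$$\log s(n,k)\asymp \log\log k+\frac{\log^2k}{\log n}.$$
In particular, every space of dimension at least $\exp(\log^2k)$ has a rank $k$ projection of norm $O(\log k)$, while on some $n$-dimensional spaces all projections of rank and corank at least $n^{\varepsilon}$ have norm at least $cn^{c\varepsilon^2}$. The upper bound is always realized by a projection onto a copy of $\ell_1^k$, $\ell_2^k$ or $\ell_\infty^k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n$-dimensional real normed space. By a projection on $X$ we mean a linear operator $P:X\to X$ with $P^2=P$. For $1\le k\le n$ put
$$s(X,k)=\min\{\|P\|:\ P \text{ is a projection on } X,\ \rank P=k\},$$
and let $s(n,k)$ be the supremum of $s(X,k)$ over all $n$-dimensional $X$. Thus $s(X,k)$ is the relative projection constant of the best complemented $k$-dimensional subspace of $X$. We have $s(n,1)=1$, and the Kadec--Snobar theorem gives $s(n,k)\le\sqrt k$. Throughout, $c$ and $C$ denote positive absolute constants whose values may change.

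Bosznay and Garay \cite{bg} showed that a generic space has no norm-one projections of rank $2,\ldots,n-1$, and they asked for quantitative estimates. The isomorphic counterpart of their question is the \emph{nontrivial projection problem}, which goes back to the ICM addresses of Pisier and Milman (see \cite{st}): does every $n$-dimensional space admit a projection of norm at most $C$ whose rank and corank tend to infinity with $n$? Pisier \cite{pisieracta} constructed an infinite-dimensional space on which all rank $k$ projections have norm at least $c\sqrt k$. In finite dimensions, the random spaces of Gluskin \cite{gluskin} and Szarek \cite{szarek} force large norms only when the rank and corank are well above $\sqrt n$; see \cite{ms} for the limitations of that method. Recently Kobos \cite{kobos} obtained lower bounds greater than $1$, independent of $n$, for projections of fixed corank. He drew attention to the lack of lower bounds for small ranks, and also to the lack of general upper bounds.

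The closest earlier result is due to Szarek and Tomczak-Jaegermann \cite{st}. They found in every $n$-dimensional space a projection of norm at most $C\log n$ onto a copy of $\ell_1^k$, $\ell_2^k$ or $\ell_\infty^k$, with $k$ about $\exp(\frac12\sqrt{\log n})$. They also showed that this is nearly optimal \emph{for these three ranges}. Their examples are the spaces $\ell_q^n$, which have norm-one projections of every rank and so give no lower bound for $s(n,k)$. Moreover, the factor $\log n$ comes from $K$-convexity and does not decrease with $k$.

Our main result determines $s(n,k)$, up to a power, in the whole range of parameters.

\begin{twr}\label{thmmain}
For all integers $3\le k\le n/2$,
$$c\left(\sqrt{\frac{\log k}{\log\log k}}+\exp\frac{c\log^2k}{\log n}\right)\le s(n,k)\le C\left(\log k+\exp\frac{C\log^2k}{\log n}\right).$$
Moreover, there is an $n$-dimensional space on which the left-hand side is a lower bound for the norms of all projections $P$ with $k\le\rank P\le n-k$.
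\end{twr}

For ranks $k=\lceil n^\varepsilon\rceil$, $0<\varepsilon<1$, the answer therefore lies between $cn^{c\varepsilon^2}$ and $C_\varepsilon n^{C\varepsilon^2}$, so polynomial lower bounds persist far below $\sqrt n$. For fixed $A\ge1$, the largest $k\le n/2$ with $s(n,k)\le\log^An$ is $\exp(\Theta_A(\sqrt{\log n\log\log n}))$. Hence the rank in \cite{st} is nearly optimal even when arbitrary ranges are allowed. For $n\ge\exp(\log^2k)$ both bounds are independent of $n$. The nontrivial projection problem then has a negative answer, but it fails by at most a factor $\log k$, so the behaviour of Pisier's space cannot occur for such $n$ and $k$.

Theorem~\ref{thmmain} follows from two more precise statements. We say that $E$ \emph{factors through $X$ with constant $\lambda$} if there are $u:E\to X$ and $v:X\to E$ with $vu=I_E$ and $\|u\|\|v\|\le\lambda$. Then $uv$ is a projection of norm at most $\lambda$ onto a $\lambda$-isomorphic copy of $E$.

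\begin{twr}\label{thmupper}
Let $\dim X=n$ and $2\le k\le m\le n$. At least one of the following holds:
\begin{enumerate}
\item[(i)] $\ell_1^k$ or $\ell_\infty^k$ factors through $X$ with constant $C\exp\bigl(C\frac{\log k\log m}{\log n}\bigr)$;
\item[(ii)] $\ell_2^m$ factors through $X$ with constant $C\log k$.
\end{enumerate}
\end{twr}

Taking $m$ about $n^{1/\log k}$, we see that every sequence of spaces of unbounded dimensions contains uniformly complemented $\ell_p^m$'s for some $p\in\{1,2,\infty\}$. This is Pisier's ``modified problem'' from \cite{st}. That qualitative conclusion also follows from the recent solution of the cotype--cotype conjecture \cite{openai}, where the constants are not estimated. Our proof is independent of \cite{openai} and does not use $K$-convexity.

\begin{twr}\label{thmlower}
There are absolute constants $q_0,C_*,c>0$ with the following property. For all integers $n\ge2$, $q\ge q_0$ and $t\ge q^{12}$ there is a norm on $\R^n$ for which every projection $P$ of rank $k\le n/2$ satisfies
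\begin{enumerate}
\item[(i)] $\|P\|\ge t^{1/6}$, if $k\ge t^{C_*q}n^{2/q}$;
\item[(ii)] $\|P\|\ge c\sqrt q$, if $k\ge t^{C_*q}$.
\end{enumerate}
\end{twr}

The proof of Theorem~\ref{thmupper} keeps the dichotomy and the blocking argument of \cite{st}. The new ingredient is a mean width estimate, Lemma~\ref{lemwidth}, which has no logarithm of the dimension. It uses nearest point maps, whose relation to the Gaussian width is studied in \cite{pz}. Keeping a random matrix close to its mean for a short Gaussian time is an idea familiar from stochastic localization \cite{el}. For recent dimension-dependent mean width estimates see \cite{pp}.

The norm in Theorem~\ref{thmlower} measures the eigenspaces of boundedly many involutions by different Orlicz perturbations of the $\ell_q$-norm. Using different sequence norms to make operators respect given subspaces is an idea found in work on unconditional structure, see \cite{kt}. Here the involutions form a quantum expander (cf.\ \cite{pisierqe}). This forces the range of a good projection to contain a large subspace on which the norm is equivalent to a Euclidean one, and we then show that this is impossible.

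Theorems~\ref{thmupper}, \ref{thmlower} and \ref{thmmain} are proved in Sections~\ref{secupper}, \ref{seclower} and \ref{secmain}. Section~\ref{secconcl} describes what is not settled here.

\section{Proof of Theorem \ref{thmupper}}\label{secupper}

Suppose that a normed space also carries a Euclidean norm $|\cdot|$. We write $G,G'$ for independent standard Gaussian vectors, $P_E$ for the orthogonal projection onto $E$, and $\ell(A)=\E\|AG\|$. Recall that $\ell(AB)\le\ell(A)\|B\|_{2\to2}$. The Schatten norms are denoted by $\|\cdot\|_{S_p}$. Besides standard Gaussian estimates and Urysohn's inequality (see \cite{pisierbook}), we use four known results.

\begin{enumerate}
\item[(A)] (Maurey and Pisier \cite[Theorem 2.2]{pisierprob}.) If $W$ is a smooth Lipschitz map from a Euclidean space to a finite-dimensional normed space, then
$\E\|W(G)-\E W(G)\|\le\frac\pi2\E\|W'(G)G'\|$.
\item[(B)] (Lust-Piquard \cite{lp}.) For symmetric matrices $A_i$ and $p\ge2$,
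$\E\|\sum G_iA_i\|_{S_p}\le C\sqrt p\,\|(\sum A_i^2)^{1/2}\|_{S_p}$.
\item[(C)] (Alon and Milman \cite{am}; see also \cite{tal}.) If $x_1,\ldots,x_N$ have norm at least $1$ and $\E\|\sum\pm x_i\|\le A$ for independent random signs, then at least $c\sqrt N/A$ of these vectors form a sequence which is $CA$-equivalent to the unit vector basis of an $\ell_\infty$-space.
\item[(D)] (Milman; see \cite[Chapter 7]{pisierbook}.) For every symmetric convex body $K\subseteq\R^n$ there is an ellipsoid $\mathcal E$, centred at $0$, such that $\mathcal E$ is covered by $C_0^n$ translates of $K$ and $\mathcal E^\circ$ is covered by $C_0^n$ translates of $K^\circ$. Here $C_0$ is absolute.
\end{enumerate}

The first lemma is the main step. It bounds the width of a portion of the unit ball when no subspace of small proportional dimension carries much of the Gaussian norm.

\begin{lem}\label{lemwidth}
Let $0<\eta,\delta\le e^{-2}$, and let $F$ be a Euclidean space of dimension at most $n$ with another norm $\|\cdot\|$. Assume that $\ell(I)\le1$, that $\tr A\le n\ell(A)$ for all operators $A$ on $F$, and that $\ell(P_E)\le\eta$ whenever $\dim E\le\delta n$. Put
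$$a=\frac{\eta^2}{\sqrt{\log(1/\delta)}},\qquad D=\{x\in F:\ \|x\|\le a,\ |x|\le\sqrt n\}.$$
Then $\E\max_{y\in D}\langle G,y\rangle\le C\sqrt\eta\,n$.
\end{lem}

\begin{proof}
Let $\varphi:F\to D$ be the Euclidean nearest point map. It is odd and $1$-Lipschitz, and it is the gradient of the convex function $x\mapsto\max_{y\in D}(\langle x,y\rangle-|y|^2/2)$. Hence $S=\varphi'$ is almost everywhere a symmetric matrix with $0\le S\le I$. Put $p=\log(1/\delta)$, $\rho=\eta/\sqrt p$ and
$$\varphi_\rho(x)=\E\,\varphi\bigl(\rho x+\sqrt{1-\rho^2}\,G\bigr),\qquad S_\rho(x)=\E\, S\bigl(\rho x+\sqrt{1-\rho^2}\,G\bigr).$$
Then $\varphi_\rho(x)\in D$, $\varphi_\rho'=\rho S_\rho$, and $\bar S:=\E S(G)=\E S_\rho(G)$. Differentiating the Gaussian density, we get
$$\partial_iS_\rho(x)=\frac{\rho}{\sqrt{1-\rho^2}}\,\E\Bigl[G_i\,S\bigl(\rho x+\sqrt{1-\rho^2}\,G\bigr)\Bigr].$$
Bessel's inequality gives $\sum_i|\partial_iS_\rho(x)\xi|^2\le2\rho^2|\xi|^2$ for all $\xi$, that is, $\sum_i(\partial_iS_\rho(x))^2\le2\rho^2I$. Using (A) in the Schatten norm and then (B), we obtain
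$$\E\|S_\rho(G)-\bar S\|_{S_p}\le C\rho\sqrt p\,n^{1/p}=C\eta\,n^{1/p}.$$

A symmetric contraction $A$ has at most $\delta n$ eigenvalues of modulus greater than $(\delta n)^{-1/p}\|A\|_{S_p}=en^{-1/p}\|A\|_{S_p}$. If $E$ is the corresponding spectral subspace, then
$$\ell(A)\le\ell(P_EA)+\ell(P_{E^\perp}A)\le\eta+en^{-1/p}\|A\|_{S_p}.$$
Consequently $\E\,\ell(S_\rho(G)-\bar S)\le C\eta$. Now apply (A) to the odd map $W(x)=\varphi_\rho(x)/\rho-\bar Sx$, whose derivative is $S_\rho-\bar S$. It gives $\E\|W(G)\|\le C\eta$, and so $\ell(\bar S)\le a/\rho+C\eta\le C\eta$. By Gaussian integration by parts,
$$\E\langle G,\varphi(G)\rangle=\tr\bar S\le n\ell(\bar S)\le C\eta n.$$
Finally, $\varphi(G)$ maximizes $\langle G,y\rangle-|y|^2/2$ over $D$. Testing this at $\sqrt\eta\,y$, we get $\sqrt\eta\langle G,y\rangle-\eta n/2\le\langle G,\varphi(G)\rangle$ for all $y\in D$. The lemma follows.
\end{proof}

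The next lemma converts many subspaces with a large Gaussian norm into a copy of $\ell_\infty^k$.

\begin{lem}\label{lemcube}
There is an absolute integer $C_1$ with the following property. Let $N=C_1k^4$, and let $E\subseteq X$ be the orthogonal sum of subspaces $E_1,\ldots,E_N$. If $\ell(P_{E_i})\ge\beta>0$ for all $i$ and $\ell(P_E)\le A\beta$, then $X$ contains a $CA$-isomorphic copy of $\ell_\infty^k$.
\end{lem}

\begin{proof}
By Auerbach's lemma every $k$-dimensional space is $k$-isomorphic to $\ell_\infty^k$, so we may assume that $A\le k$. The vectors $Z_i=P_{E_i}G/\beta$ are independent and symmetric. The equivalence of Gaussian moments and the Paley--Zygmund inequality give $\mathbb P(\|Z_i\|\ge1/2)\ge c$. Hence, with probability at least $c/2$, at least $cN/2$ of the $Z_i$ have norm at least $1/2$. With probability at least $1-c/3$, the average of $\|\sum\pm Z_i\|$ over the signs is at most $3A/c$. Fix an outcome with both properties. Discarding vectors does not increase this average, so (C) gives a $CA$-isomorphic copy of an $\ell_\infty$-space of dimension at least $c\sqrt N/A\ge k$.
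\end{proof}

We now combine the two lemmas. Below, $c_0$ is a sufficiently small and $C_2$ a sufficiently large absolute constant.

\begin{lem}\label{lemoneside}
Let $\dim X=n$ and $2\le k\le m\le n^{c_0}$. Suppose that $X$ contains no $C_2\exp\bigl(C_2\frac{\log k\log m}{\log n}\bigr)$-isomorphic copy of $\ell_\infty^k$. Let $|\cdot|_0$ be a Euclidean norm on $X$ whose unit ball $\mathcal E$ is covered by $C_0^n$ translates of the unit ball $B_X$. Then there is a subspace $F$ with $\dim F\ge3n/4$ such that
$$\E\|G_F\|\le C\sqrt{n\log k},\qquad \|x\|\le C\sqrt{\frac{n\log k}{m}}\,|x|_0\quad\text{for }x\in F,$$
where $G_F$ is the standard Gaussian vector of $(F,|\cdot|_0)$.
\end{lem}

\begin{proof}
Choose $u:\ell_2^n\to X$ of maximal $|\det u|$ subject to $\ell(u)=1$, and use it to transfer the Euclidean norm $|\cdot|$ to $X$. Then $\ell(I)=1$. Differentiating the inequality $\det(I+\varepsilon A)\le(1+\varepsilon\ell(A))^n$ at $\varepsilon=0^+$, we get $\tr A\le n\ell(A)$. Orthogonality and $\ell$ will refer to $|\cdot|$. Let $\eta$ be a small absolute constant, specified below independently of $C_2$. Put $N=C_1k^4$ and $\delta=1/(20N)$.

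Select, for as long as possible, mutually orthogonal subspaces $E_i$ with $\dim E_i\le\delta n$ and $\ell(P_{E_i})>\eta$. If $C_2\ge C/\eta$, then by Lemma~\ref{lemcube} there are fewer than $N$ of them. The orthogonal complement $F_1$ of their sum has codimension at most $n/20$, and $\ell(P_E)\le\eta$ for all $E\subseteq F_1$ with $\dim E\le\delta n$.

Next, take a maximal orthonormal system of vectors with $\|e_i\|>m^{-1/2}$. Suppose that it has at least $n/20$ elements, and let
$$J=\lfloor\log(n/20)/\log N\rfloor\ge c\log n/\log k.$$
For $0\le j\le J$, let $\beta_j$ be the minimum of $\ell(P_E)$ over the subspaces $E$ spanned by $N^j$ of the $e_i$. As $\beta_0\ge1/m$ and $\beta_J\le1$, we have $\beta_{j+1}\le m^{1/J}\beta_j$ for some $j$. Split a set realizing $\beta_{j+1}$ into $N$ equal parts. Lemma~\ref{lemcube} then gives a $Cm^{1/J}$-isomorphic copy of $\ell_\infty^k$, contrary to the assumption. Thus the orthogonal complement $F_2$ of the system has codimension at most $n/20$, and $\|x\|\le|x|/\sqrt m$ on $F_2$.

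Apply Lemma~\ref{lemwidth} to $F_3=F_1\cap F_2$, and let $a$ and $D$ be as in that lemma. Suppose that $|x|_0\le a|x|/\sqrt n$ on some subspace $E\subseteq F_3$ with $\dim E\ge n/10$. The ball $B=\{x\in E:|x|\le\sqrt n\}$ lies in $a\mathcal E$, so it is covered by $C_0^n$ translates of $aB_X$. Two points of $B$ in the same translate differ by an element of $2(D\cap E)$. Hence the volume radius of $D\cap E$ in $E$ is at least $\frac12C_0^{-10}\sqrt n$. Urysohn's inequality gives $\E\max_{y\in D}\langle G,y\rangle\ge cn$. We choose $\eta$ so small that this contradicts Lemma~\ref{lemwidth}.

Diagonalizing $|\cdot|_0$ with respect to $|\cdot|$ on $F_3$, we therefore find $F\subseteq F_3$ with $\dim F\ge4n/5$ on which
$$|x|\le\frac{\sqrt n}{a}|x|_0\le C\sqrt{n\log k}\,|x|_0.$$
Both assertions follow, since $\ell(P_F)\le1$ and $F\subseteq F_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmupper}]
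If $X$ contains a $\lambda$-isomorphic copy of $\ell_\infty^k$, then $\ell_\infty^k$ factors through $X$ with constant $\lambda$, by the Hahn--Banach theorem. If $X^*$ contains one, then by duality $\ell_1^k$ factors through $X$ with constant $\lambda$. One can always take $\lambda=k$, and this gives (i) when $m>n^{c_0}$.

We may therefore assume that Lemma~\ref{lemoneside} applies to both $X$ and $X^*$. Identify these spaces with $\R^n$ so that the ellipsoid from (D) is the standard ball. Intersecting the two subspaces given by the lemma, we get a subspace $F$ with $\dim F\ge n/2$ on which its estimates hold for both norms. Let $u:\ell_2^m\to F$ be a matrix with independent standard Gaussian entries. By Chevet's inequality,
$$\E\|u:\ell_2^m\to X\|\le C\Bigl(\E\|G_F\|+\sqrt m\max_{x\in F,\,|x|_0=1}\|x\|\Bigr)\le C\sqrt{n\log k},$$
and the same bound holds for $\|u:\ell_2^m\to X^*\|=\|u^T:X\to\ell_2^m\|$. Since $2\le m\le n^{c_0}$, the least singular value of $u$ is at least $\sqrt n/2$ with probability at least $1/2$. Hence, for some realization, $v=(u^Tu)^{-1}u^T$ satisfies $vu=I$ and $\|u\|\|v\|\le C\log k$.
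\end{proof}

\section{Proof of Theorem \ref{thmlower}}\label{seclower}

In this section $q_0$ is a sufficiently large absolute constant, $q\ge q_0$ and $t\ge q^{12}$. The letter $H$ stands for $t^{Cq}$, where the absolute constant $C$ may grow from one occurrence to the next. We write $\|A\|_q$ for the norm of an operator on $\ell_q^n$. Powers, moduli and inequalities of vectors are taken coordinatewise. For a signed permutation matrix $g$, the underlying permutation of the indices is also denoted by $g$.

We start by choosing the involutions.

\begin{lem}\label{lemexp}
There is a set $\{g_1,\ldots,g_r\}$ of signed permutation $n\times n$ matrices, closed under $g\mapsto-g$, with $r\le C$ and $g_i^2=I$, such that the map
$$\Phi(A)=\frac1{2r}\sum_{i=1}^r(A+g_iAg_i)$$
satisfies $\|\Phi A\|_{\HS}\le(1-\gamma)\|A\|_{\HS}$ whenever $\tr A=0$. Here $\gamma>0$ is absolute.
\end{lem}

\begin{proof}
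Kassabov \cite{kassabov} proved that the symmetric groups have generating sets of bounded size whose Kazhdan constants are bounded away from $0$. Write each generator as a product of two involutions. Take these involutions, a diagonal sign matrix $D$ with $\lfloor n/2\rfloor$ negative entries, and the negatives of all these matrices.

Let $\tr A=0$ and $\Delta=\max_i\|A-g_iAg_i\|_{\HS}$. Let $B$ be the orthogonal projection of $A$ onto the matrices commuting with all permutations. The bound on the Kazhdan constant gives $\|A-B\|_{\HS}\le C\Delta$. The matrix $B$ has zero diagonal and equal off-diagonal entries, so
$$\|B\|_{\HS}\le\|B-DBD\|_{\HS}\le\Delta+2\|A-B\|_{\HS}.$$
Thus $\|A\|_{\HS}\le C\Delta$. It remains to note that $\Phi$ is an average of orthogonal projections fixing $I$, and that $\langle A-\Phi A,A\rangle=\frac1{4r}\sum_i\|A-g_iAg_i\|^2_{\HS}$.
\end{proof}

Put $Q_i=(I+g_i)/2$. Each $I-Q_i$ is again one of the $Q_j$, and
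\begin{equation}\label{eqphi}
A-\Phi A=\frac2r\sum_{i=1}^rQ_iA(I-Q_i).
\end{equation}
To each $Q_i$ we attach its own periodic set of scales. Let $L=100\cdot2^{2r+2}$ and
$$\Lambda_i=\{100\cdot2^{2i-1},\,100\cdot2^{2i}\}+L\mathbb Z.$$
For every $i$ and every integer $d$,
\begin{equation}\label{eqsidon}
\text{there is } z\in\Lambda_i \text{ with } \dist(z+d,\Lambda_j)\ge10 \text{ for all } j\ne i.
\end{equation}
Indeed, if both listed points of $\Lambda_i$ failed, we would have $2^{2i-1}\equiv2^b-2^a\pmod{2^{2r+2}}$ for some $a,b\in\{1,\ldots,2r\}\setminus\{2i-1,2i\}$. This congruence must be an equality, which forces $a=2i-1$.

Choose smooth functions $w_i:\R\to[0,1]$ with $|w_i'|\le1/2$ and $|w_i''|\le C$, equal to $1$ within distance $2$ of $\Lambda_i$ and to $0$ at distance at least $5$ from $\Lambda_i$. Let $\phi_i(0)=0$ and
$$\phi_i(u)=u^q\,t^{\,qw_i(\log_tu)}\quad(u>0),\qquad M_i(x)=\sum_{v=1}^n\phi_i(|x_v|)\quad(x\in\R^n).$$
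We have $\phi_i(u)=\exp(qf(\log u))$, where $1/2\le f'\le3/2$ and $|f''|\le C$. In particular,
\begin{equation}\label{eqgrowth}
\phi_i(\theta u)\ge\theta^{q/2}\phi_i(u)\qquad\text{for }\theta\ge1.
\end{equation}
Since $q(f')^2+f''-2f'\ge0$, the function $u\mapsto\phi_i(\sqrt u)$ is convex, and so is $\phi_i$. Let $\|\cdot\|_{(i)}$ be the Orlicz norm with unit ball $\{M_i\le1\}$. It is invariant under signed permutations, and $\|x\|_q\le\|x\|_{(i)}\le t\|x\|_q$. The norm in Theorem~\ref{thmlower} is
$$\|x\|=\max_{1\le i\le r}\|Q_ix\|_{(i)}.$$
It satisfies $\frac12\|x\|_q\le\|x\|\le t\|x\|_q$. Operator norms without a subscript refer to it.

The next two lemmas show that bounded operators almost commute with the $g_i$.

\begin{lem}\label{lemdisjoint}
Let $\|T\|\le1$ and $N=t^{qL}$. If $x_1,\ldots,x_N\in\ker Q_i$ are disjointly supported and $\|x_l\|_q\le1$, then
$$\Bigl(\frac1N\sum_{l=1}^N\|Q_iTx_l\|_q^q\Bigr)^{1/q}\le\frac{L^2}{t}.$$
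\end{lem}

\begin{proof}
For an integer $0\le a<L$, let $x^{[a]}$ be the restriction of $x$ to the coordinates with $\log_t|x_v|\in[a,a+1)+L\mathbb Z$. If $x\in\ker Q_i$, then $|x|$ is invariant under the permutation $g_i$, so $x^{[a]}\in\ker Q_i$. Fix $0\le a,b<L$ and put $y_l=Q_iTx_l^{[a]}$. By Minkowski's inequality, it suffices to prove that the average of $\|y_l^{[b]}\|_q^q$ is at most $t^{-q}$.

Take $z$ from \eqref{eqsidon} for $d=a-b$, and an integer $0\le p<L$ with $b-p\equiv z\pmod L$. Divide the indices $l$ into groups of size $t^{qp}$. For one group and arbitrary signs, consider $x=t^{-p}\sum\pm x_l^{[a]}$. Then $Q_ix=0$ and $\|x\|_q\le1$. For $j\ne i$ and $x_v\ne0$, the number $\log_t|x_v|$ is at distance at least $9$ from $\Lambda_j$. Hence $M_j(x)=\|x\|_q^q\le1$, and so $\|Q_jx\|_{(j)}\le1$. It follows that $\|x\|\le1$, and therefore $M_i(t^{-p}\sum\pm y_l)\le1$.

Average over the signs. Jensen's inequality and the superadditivity of $u\mapsto\phi_i(\sqrt u)$ give $\sum M_i(t^{-p}y_l)\le1$. The logarithms to base $t$ of the moduli of the non-zero entries of $t^{-p}y_l^{[b]}$ are within distance $1$ of $\Lambda_i$. Thus $M_i(t^{-p}y_l)\ge t^{q-qp}\|y_l^{[b]}\|_q^q$, which gives the required bound in each group.
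\end{proof}

To pass to arbitrary vectors we use weights. Let $\kappa=q/(q-2)$, which is the exponent conjugate to $q/2$, and put
$$\mathcal W=\{h\in\R^n:\ h\ge0,\ \|h\|_\kappa\le1\},\qquad |x|_h=\Bigl(\sum_vh_vx_v^2\Bigr)^{1/2}.$$
The set $\mathcal W$ is convex, and $|x|_h\le\|x\|_q$ for $h\in\mathcal W$. The following argument is in the spirit of the Kadec--Pe\l czy\'nski dichotomy.

\begin{lem}\label{lemcommute}
For every operator $T$ and every integer $m\ge1$ there is $h\in\mathcal W$ such that
$$\|(T-\Phi^mT)x\|_q\le m\|T\|\bigl(Ct^{-1}\|x\|_q+H|x|_h\bigr)\qquad\text{for all }x.$$
\end{lem}

\begin{proof}
Assume that $\|T\|=1$, fix $i$ and put $A=Q_iT$, so that $\|A\|_q\le t$. Let
$$\mathcal B=\{x\in\ker Q_i:\ \|x\|_q=1,\ \|Ax\|_q\ge(L^2+3)/t\}.$$
Put $N=t^{qL}$, $\theta=t^{-2q}/N$ and $\beta=t^{-2}\sqrt\theta$. We claim that every convex combination of the vectors $x^2$, $x\in\mathcal B$, has $\ell_{q/2}$-norm at least $\beta^2$.

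Otherwise there is a finitely valued random vector $x\in\mathcal B$ for which $f=(\E x^2)^{1/2}$ satisfies $\|f\|_q<\beta$. Let $x'$ be the restriction of $x$ to the set $\{|x|>f/\sqrt\theta\}$. Then $\|x-x'\|_q\le t^{-2}$, and $\mathbb P(x'_v\ne0)\le\theta$ for every $v$. Take independent copies $x_1,\ldots,x_N$. Let $x_l''$ be obtained from $x_l'$ by deleting the coordinates that lie in the support of another $x'_j$. By independence,
$$\E\|x_l'-x_l''\|_q^q\le N\theta=t^{-2q}.$$
The vectors $x_l''$ are disjointly supported. They lie in $\ker Q_i$, because all restrictions were made to $g_i$-invariant sets. Lemma~\ref{lemdisjoint} and Minkowski's inequality give
$$\frac{L^2+3}{t}\le\Bigl(\E\,\frac1N\sum_l\|Ax_l\|_q^q\Bigr)^{1/q}\le\frac{L^2}{t}+2t\cdot t^{-2}.$$
This contradiction proves the claim.

By separation there is $h\in\mathcal W$ with $|x|_h\ge\beta$ on $\mathcal B$. Hence $\|Ax\|_q\le(L^2+3)t^{-1}\|x\|_q+t\beta^{-1}|x|_h$ on $\ker Q_i$. For arbitrary $x$ we have $|(I-Q_i)x|_h\le|x|_{h'}$, where $h'=(h+h\circ g_i)/2$. So $Q_iT(I-Q_i)$ belongs to the class of operators $B$ such that, for some $h\in\mathcal W$,
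$$\|Bx\|_q\le(L^2+3)t^{-1}\|x\|_q+t\beta^{-1}|x|_h\qquad\text{for all }x.$$
This class is convex, since $|x|_h$ is concave in $h$, and it is invariant under conjugation by signed permutations. By \eqref{eqphi} it contains $\frac12\Phi^j(T-\Phi T)$ for every $j\ge0$. Summing over $0\le j<m$ completes the proof.
\end{proof}

We shall use the following standard change of density (cf.\ \cite{jj}). For every operator $A$ and every $h\in\mathcal W$ there is $h^A\in\mathcal W$ such that
\begin{equation}\label{eqdensity}
|Ax|_h\le\|A\|_q\,|x|_{h^A}\qquad\text{for all }x.
\end{equation}
Indeed, let $\|A\|_q=1$. Comparing the $q$-th moments of Gaussian sums, we get for every finite family
$$\sum_l|Ax_l|_h^2\le\Bigl\|\sum_l(Ax_l)^2\Bigr\|_{q/2}\le\Bigl\|\sum_lx_l^2\Bigr\|_{q/2}=\max_{h'\in\mathcal W}\sum_l|x_l|^2_{h'}.$$
The minimax theorem, applied to $h'\in\mathcal W$ and to the matrices $\sum x_lx_l^T$ of trace one, yields \eqref{eqdensity}.

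Expansion now produces a large subspace of the range of a good projection on which the norm is equivalent to a Euclidean one. It is essential that no constant depends on $n$.

\begin{lem}\label{lemeuclid}
Let $P$ be a projection of rank $1\le k\le n/2$ with $\|P\|\le t^{1/6}$. Then there are $h\in\mathcal W$ and a subspace $Y_1$ of the range of $P$ such that $\dim Y_1\ge k/H$ and $\|y\|_q\le H|y|_h$ on $Y_1$.
\end{lem}

\begin{proof}
Choose an integer $m\le Cq\log t$ with $37(1-\gamma)^{2m/q}\le t^{-8}$, and put $S=P-\Phi^mP$. Then $\|P\|_q\le2t^{7/6}$ and $\|S\|_q\le4t^{7/6}$. Since $q\le t^{1/12}$, Lemma~\ref{lemcommute} gives $h_0\in\mathcal W$ with
\begin{equation}\label{eqS}
\|Sx\|_q\le t^{-2/3}\|x\|_q+H|x|_{h_0}.
\end{equation}
After averaging $h_0$ with a constant weight, we may assume that it is strictly positive.

\emph{Step 1: a common weight.} Write $\Phi^mA=\E\,gAg^{-1}$, where $g$ is a random signed permutation with the same distribution as $g^{-1}$. For $\nu\in\R^n$ put $K\nu=\E\,\nu\circ g$. Define elements of $\mathcal W$ by
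$$h_{j+1}=\tfrac13\bigl(h_j^P+h_j^S+(K(h_j^\kappa))^{1/\kappa}\bigr),\qquad h=\sum_{j\ge0}2^{-j-1}h_j.$$
As $h\ge h_0/2$, inequality \eqref{eqS} holds with $h$ in place of $h_0$. By \eqref{eqdensity}, the norms of $P$ and $S$ on $(\R^n,|\cdot|_h)$ are at most $\sqrt6\cdot4t^{7/6}\le t^2$. Minkowski's inequality gives $(K(h^\kappa))^{1/\kappa}\le6h$. So $\nu=h^\kappa$ satisfies $K\nu\le36\nu$.

\emph{Step 2: expansion with this weight.} For $\omega>0$ let
$$\|A\|_{\HS,\omega}^2=\sum_{v,w}\frac{\omega_v}{\omega_w}A_{vw}^2.$$
This is the Hilbert--Schmidt norm on $(\R^n,|\cdot|_\omega)$. Consider $\Psi(A)=\Phi^mA-\frac{\tr A}{n}I$. For $\omega=1$, its norm is at most $(1-\gamma)^m$ by Lemma~\ref{lemexp}. Next, the Cauchy--Schwarz inequality gives
$$(\Phi^mA)_{vw}^2\le\E[\nu_{gw}]\;\E\bigl[A_{gv,gw}^2/\nu_{gw}\bigr]\le36\,\nu_w\,\E\bigl[A_{gv,gw}^2/\nu_{gw}\bigr].$$
Multiply by $\nu_v/\nu_w$, sum, and use $K\nu\le36\nu$ again. We obtain $\|\Phi^mA\|_{\HS,\nu}\le36\|A\|_{\HS,\nu}$. Since $(\tr A)^2/n\le\sum_vA_{vv}^2$, the norm of $\Psi$ for $\omega=\nu$ is at most $37$. We have $h=\nu^{1-2/q}$, so Stein--Weiss interpolation between weighted $\ell_2$-spaces bounds the norm of $\Psi$ for $\omega=h$ by $37(1-\gamma)^{2m/q}\le t^{-8}$. As $\|P\|_{\HS,h}\le t^2\sqrt k$, the operator $R=\Psi(P)$ satisfies
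$$S=P-\tfrac knI-R,\qquad\|R\|_{\HS,h}\le t^{-6}\sqrt k.$$

\emph{Step 3: a determinant estimate.} Let $Y$ be the range of $P$, let $\alpha=1-k/n\ge1/2$, and let $U=PS^2|_Y$. For $y\in Y$ we have $Uy=\alpha^2y-P(\alpha I+S)Ry$. Thus the Hilbert--Schmidt norm of $U-\alpha^2I$ on $(Y,|\cdot|_h)$ is at most $2t^{-2}\sqrt k\le\sqrt k/12$. By Schur's inequality, at most $k/2$ eigenvalues of $U$ have modulus less than $1/8$. So there is a real $U$-invariant subspace $Y_0$, of dimension $k'\ge k/2$, on which $|\det U|\ge8^{-k'}$.

Applying \eqref{eqS} twice, and using $\|P\|_q\le2t^{7/6}$ and $|Sy|_h\le t^2|y|_h$, we get
$$\|Uy\|_q\le\tfrac1{32}\|y\|_q+H_1|y|_h$$
for some fixed $H_1=t^{Cq}$. Let $|\cdot|_*$ be the norm of the ellipsoid of maximal volume in the unit ball of $(Y_0,\|\cdot\|_q)$. Since $|y|_h\le\|y\|_q\le|y|_*$, there are coordinates $\xi_j$ on $Y_0$ with $|y|_h^2=\sum\xi_j^2$ and $|y|_*^2=\sum a_j^2\xi_j^2$, where $a_j\ge1$. Then
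$$\|Uy\|_q^2\le\sum_j\Bigl(\frac{a_j^2}{512}+2H_1^2\Bigr)\xi_j^2.$$
Hence $U$ maps the ellipsoid of this quadratic form into the unit ball of $Y_0$. By the maximality of the volume,
$$64^{-k'}\le(\det U|_{Y_0})^2\le\prod_{j=1}^{k'}\Bigl(\frac1{512}+\frac{2H_1^2}{a_j^2}\Bigr).$$
Let $d$ be the number of indices with $a_j\le32H_1$. Their factors are at most $4H_1^2$, and the other factors are at most $1/256$. Therefore $4^{k'}\le(1024H_1^2)^d$, which gives $d\ge k/H$. On the corresponding $d$-dimensional coordinate subspace $Y_1$ we have $\|y\|_q\le|y|_*\le32H_1|y|_h$.
\end{proof}

This lemma suffices for part (i). For part (ii) we replace Gaussian variables by their signs, as in the classical estimate of the projection constant of $\ell_2$ in $L_q$. If $Z$ is a centred Gaussian vector in $\R^n$, let
$$\sigma(Z)=(\E Z^2)^{1/2},\qquad Z^\flat=\sqrt{\pi/2}\;\sigma(Z)\sgn Z.$$
The last lemma controls the effect of a low rank operator on the error $Z^\flat-Z$.

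\begin{lem}\label{lemsign}
Let $d\le k$, let $B:\ell_2^d\to\ell_q^n$ have norm at most $\beta$, and let $Z=BG$. For $V\subseteq\{1,\ldots,n\}$ put $W=1_V(Z^\flat-Z)$. If $\rank A\le k$ and $h\in\mathcal W$, then
$$\E|AW|_h^2\le16\,\|A\|_q^2\,\beta^2\sqrt k.$$
\end{lem}

\begin{proof}
Choose a strictly positive probability vector $\mu\ge(h^A)^\kappa/2$, and put $\omega=\mu^{1-2/q}\in\mathcal W$. Let $R$ be the $|\cdot|_\omega$-orthogonal projection with kernel $\ker A$. By \eqref{eqdensity}, $|Ax|_h\le2\|A\|_q|Rx|_\omega$.

Write $Z_v=\mu_v^{1/q}\tau_v\langle\theta_v,G\rangle$ with $\tau_v\ge0$ and unit vectors $\theta_v$, and put $\rho_{vw}=\langle\theta_v,\theta_w\rangle$. Since $\|B\theta_v\|_q\le\beta$ and $q\ge6$,
$$\sum_w\mu_w\tau_w^6\rho_{vw}^6\le\beta^6,\qquad\sum_v\mu_v\tau_v^2=\E|Z|_\omega^2\le\beta^2d.$$
For $\chi(u)=\sqrt{\pi/2}\,\sgn u-u$ we have
$$\E\,\chi(\langle\theta_v,G\rangle)\chi(\langle\theta_w,G\rangle)=\arcsin\rho_{vw}-\rho_{vw},$$
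which has modulus at most $|\rho_{vw}|^3$. Let $b=\beta k^{1/4}$, and split $W=W'+W''$ according to whether $\tau_v\le b$ or $\tau_v>b$. Then $\E|W'|_\omega^2\le b^2$. The covariance operator $\Sigma$ of $W''$ in $(\R^n,|\cdot|_\omega)$ satisfies
$$\tr\Sigma^2\le\sum_v\mu_v\tau_v^2\sum_{w:\,\tau_w>b}\mu_w\tau_w^2\rho_{vw}^6\le b^{-4}\beta^8d.$$
Hence $\E|RW''|_\omega^2=\tr(R\Sigma)\le\sqrt{k\tr\Sigma^2}\le k\beta^4/b^2=b^2$. Altogether $\E|RW|^2_\omega\le4b^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlower}]
Since $t^{1/6}\ge\sqrt q$, in both parts we may suppose that $\|P\|\le t^{1/6}$. Take $h$ and $Y_1$ from Lemma~\ref{lemeuclid}, put $d=\dim Y_1$, and let $u:\ell_2^d\to(Y_1,|\cdot|_h)$ be an isometry. Then $\|u:\ell_2^d\to\ell_q^n\|\le H$. In particular, every coordinate of $\sigma(uG)$ is at most $H$, and so
\begin{equation}\label{eqprofile}
\sqrt{k/H}\le\sqrt d=|\sigma(uG)|_h\le\|\sigma(uG)\|_q\le Hn^{1/q}.
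\end{equation}
This is impossible under the assumption of (i) if $C_*$ is large, so (i) is proved.

We turn to (ii). Let $\Gamma$ be the positive multiple of $uG$ for which the vectors $\sigma_i=\sigma(Q_i\Gamma)$ satisfy $\max_i\|\sigma_i\|_{(i)}=1$. Then $\|\sigma(\Gamma)\|_q\le2$. By \eqref{eqprofile}, $\Gamma=BG$ with $\|B:\ell_2^d\to\ell_q^n\|\le H/\sqrt k$.

We first construct a bounded substitute for $\Gamma$. Let $K_0\nu=\sum_i\nu\circ g_i$, and define $f\ge\sigma(\Gamma)$ by
$$f^q=\sum_{j\ge0}(2r)^{-j}K_0^j\bigl(\sigma(\Gamma)^q\bigr).$$
Then $\|f\|_q\le4$ and $f\circ g_i\le(2r)^{1/q}f\le2f$. Put $f_i=\max(f,f\circ g_i)$ and
$$V_i=\{v:\ \phi_i(f_i(v))\ne f_i(v)^q\}.$$
The set $V_i$ is $g_i$-invariant, and on it $\log_tf$ is within distance $6$ of $\Lambda_i$. Thus $V_1,\ldots,V_r$ are disjoint. Let $V_0$ be the complement of their union, and define
$$\widetilde\Gamma=1_{V_0}\Gamma^\flat+\sum_{i=1}^r1_{V_i}\Bigl((Q_i\Gamma)^\flat+((I-Q_i)\Gamma)^\flat\Bigr).$$
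Since $\sigma_j\le\frac32f$ for all $j$, we have $|\widetilde\Gamma|\le4f$. The operation $\flat$ preserves both eigenspaces of $g_i$, so
$$Q_i\widetilde\Gamma=1_{V_i}(Q_i\Gamma)^\flat+Q_i\bigl(1_{V_i^c}\widetilde\Gamma\bigr).$$
Moreover $M_i(1_{V_i^c}f_i)\le\|f_i\|_q^q\le8^q$, and \eqref{eqgrowth} gives $\|1_{V_i^c}f_i\|_{(i)}\le64$. Therefore, for every outcome,
\begin{equation}\label{eqbounded}
\|\widetilde\Gamma\|\le\sqrt{\pi/2}+4\cdot64\le300.
\end{equation}

We now show that $P\widetilde\Gamma$ retains the Gaussian tails of $\Gamma$. Fix $i$ with $\|\sigma_i\|_{(i)}=1$, so that the numbers $p_v=\phi_i(\sigma_i(v))$ sum to $1$. Define $\omega_v=t^{-q}p_v/\sigma_i(v)^2$, with $\omega_v=0$ if $\sigma_i(v)=0$. As $\omega\le\sigma_i^{q-2}$ and $\|\sigma_i\|_q\le1$, we have $\omega\in\mathcal W$. Since $P\Gamma=\Gamma$,
$$Q_iP\widetilde\Gamma=Q_i\Gamma+\Xi,\qquad\text{where }\Xi=Q_iP(\widetilde\Gamma-\Gamma).$$
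The vector $\widetilde\Gamma-\Gamma$ is a sum of $2r+1$ vectors of the form considered in Lemma~\ref{lemsign}, with $\beta=H/\sqrt k$. By that lemma and Chebyshev's inequality,
$$\sum_vp_v\,\mathbb P\bigl(|\Xi_v|>\sigma_i(v)\bigr)\le t^q\,\E|\Xi|_\omega^2\le\frac H{\sqrt k}\le\frac12e^{-3q},$$
provided that $k\ge t^{C_*q}$ with $C_*$ large. A standard Gaussian variable exceeds $2\sqrt q$ with probability at least $e^{-3q}$. Hence
$$\sum_vp_v\,\mathbb P\bigl(|(Q_iP\widetilde\Gamma)_v|\ge\sqrt q\,\sigma_i(v)\bigr)\ge\frac12e^{-3q}.$$
By \eqref{eqgrowth} we have $\phi_i(e^8\sigma_i(v))\ge e^{4q}p_v$, and so
$$\E\,M_i\bigl(e^8q^{-1/2}Q_iP\widetilde\Gamma\bigr)\ge\tfrac12e^{q}>1.$$
Thus $\|P\widetilde\Gamma\|>e^{-8}\sqrt q$ for some outcome. Together with \eqref{eqbounded}, this proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secmain}

It remains to choose the parameters.

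\begin{proof}[Proof of Theorem \ref{thmmain}]
The upper bound is Theorem~\ref{thmupper} with $m=k$. For the lower bound we may assume that $k$ is large, since non-zero projections have norm at least $1$. If $k\le\rank P\le n-k$, then $P$ or $I-P$ has rank in $[k,n/2]$, and $\|I-P\|\le2\|P\|$. It is therefore enough to treat ranks in $[k,n/2]$. Put $x=\log^2k/\log n$, and let $C_3$ be a large absolute constant.

Suppose first that $x\le C_3\log\log k$. Let $q$ be the largest integer with $q^{12C_*q}\le k$, and let $t=q^{12}$. Theorem~\ref{thmlower}(ii) gives the lower bound $c\sqrt{\log k/\log\log k}$. This suffices, because $e^{cx}\le(\log k)^{1/4}$ for small $c$.

Suppose now that $x>C_3\log\log k$. Take
$$q=\Bigl\lceil q_0\frac{\log n}{\log k}\Bigr\rceil,\qquad t=\bigl\lfloor k^{1/(2C_*q)}\bigr\rfloor.$$
Then $q_0\le q\le2q_0(\log k)/x\le\log k$ and $n^{2/q}\le\sqrt k$, so $t^{C_*q}n^{2/q}\le k$. If $C_3$ is large enough, then
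$$\log t\ge\frac{x}{8C_*q_0}\ge12\log\log k,$$
and in particular $t\ge q^{12}$. Theorem~\ref{thmlower}(i) gives the lower bound $t^{1/6}\ge\max(e^{cx},\log^2k)$.
\end{proof}

\section{Concluding remarks}\label{secconcl}

The constants in Theorem~\ref{thmmain} are absolute, but we have not optimized them. As a result, the lower bound exceeds $1$ only when the rank and the corank are larger than an absolute constant. The question in \cite{kobos}, which concerns all ranks from $2$ to $n-1$ at once, is thus answered here only after excluding a bounded number of ranks at each end.

For large $n$ we have placed $s(n,k)$ between $c\sqrt{\log k/\log\log k}$ and $C\log k$, so the exact power of the logarithm is not determined. The proof of Theorem~\ref{thmupper} loses a factor $\sqrt{\log k}$ in $X$ and another one in $X^*$, whereas the spaces of Theorem~\ref{thmlower} exhibit only one such loss. This suggests the following question.

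\begin{question}
Is it true that $\limsup_{n\to\infty}s(n,k)=(\log k)^{1/2+o(1)}$ as $k\to\infty$?
\end{question}

\begin{thebibliography}{99}

\bibitem{am} N. Alon, V. D. Milman, \emph{Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces}, Israel J. Math. 45 (1983), 265--280.

\bibitem{bg} A. P. Bosznay, B. M. Garay, \emph{On norms of projections}, Acta Sci. Math. (Szeged) 50 (1986), 87--92.

\bibitem{el} R. Eldan, J. Lehec, \emph{Bounding the norm of a log-concave vector via thin-shell estimates}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{gluskin} E. D. Gluskin, \emph{Finite-dimensional analogues of spaces without a basis}, Dokl. Akad. Nauk SSSR 261 (1981), 1046--1050.

\bibitem{jj} W. B. Johnson, L. Jones, \emph{Every $L_p$ operator is an $L_2$ operator}, Proc. Amer. Math. Soc. 72 (1978), 309--312.

\bibitem{kassabov} M. Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. 170 (2007), 327--354.

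\bibitem{kobos} T. Kobos, \emph{Finite-dimensional normed spaces without small-norm hyperplane projections}, arXiv:2610.09113.

\bibitem{kt} R. Komorowski, N. Tomczak-Jaegermann, \emph{Banach spaces without local unconditional structure}, Israel J. Math. 89 (1995), 205--226.

\bibitem{lp} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I 303 (1986), 289--292.

\bibitem{ms} P. Mankiewicz, S. J. Szarek, \emph{Random Banach spaces. The limitations of the method}, arXiv:math/9305203.

\bibitem{openai} OpenAI, \emph{The cotype--cotype conjecture under the approximation property}, preprint, 2026, github.com/openai/math.

\bibitem{pp} G. Paouris, R. Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem{pz} R. Pathak, N. Zhivotovskiy, \emph{Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes}, arXiv:2603.02714.

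\bibitem{pisieracta} G. Pisier, \emph{Counterexamples to a conjecture of Grothendieck}, Acta Math. 151 (1983), 181--208.

\bibitem{pisierprob} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in: Probability and Analysis, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{pisierbook} G. Pisier, \emph{The Volume of Convex Bodies and Banach Space Geometry}, Cambridge University Press, 1989.

\bibitem{pisierqe} G. Pisier, \emph{Quantum expanders and geometry of operator spaces}, arXiv:1209.2059.

\bibitem{szarek} S. J. Szarek, \emph{The finite dimensional basis problem with an appendix on nets of Grassmann manifolds}, Acta Math. 151 (1983), 153--179.

\bibitem{st} S. J. Szarek, N. Tomczak-Jaegermann, \emph{On the nontrivial projection problem}, Adv. Math. 221 (2009), 331--342.

\bibitem{tal} M. Talagrand, \emph{Embedding of $\ell_k^\infty$ and a theorem of Alon and Milman}, in: Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 289--293.

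\end{thebibliography}

\end{document}
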